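\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\cK}{\mathcal K}
\newcommand{\ttg}{\mathtt g}
\newcommand{\mm}{\mathsf m}
\newcommand{\ee}{\mathsf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Poincar\'e--Einstein 4-manifolds with a cusp and prescribed conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a principal circle bundle over a closed oriented surface of positive genus. We prove that every circle-invariant conformal class on $P$ is the conformal infinity of a complete Einstein metric on $(0,\infty)\times P$ whose second end is a cusp. Li and Liu obtained such metrics for special classes, in which the metric on the surface is prescribed but the connection is not. More generally, we fill in every conformal class with a continuous symmetry on a closed aspherical 3-manifold. No smallness or curvature condition is imposed.
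\end{abstract}

\maketitle

\section{Introduction}

Einstein metrics in this paper are 4-dimensional and satisfy $\Ric_h=-3h$. An end $(0,\epsilon)\times N$ is \emph{Poincar\'e--Einstein} (PE) if $\rho^2h$ extends to a smooth metric on $[0,\epsilon)\times N$ for some defining function $\rho$. The conformal class induced on $N$ is its \emph{conformal infinity}. We ask which conformal classes occur when there is a second end of the following kind.

\begin{definition}\label{def:cusp}
Let $P\to\Sigma$ be a principal $\bS^1$-bundle over a closed oriented surface of genus $\ttg\ge1$. An end $(s_0,\infty)\times P$ is a \emph{cusp} if $|\nabla^k(h-h_0)|_{h_0}=O(e^{-\delta s})$ for some $\delta>0$ and all $k$, where
\begin{equation}\label{eq:cusp}
h_0=ds^2+e^{-2E_0s}\eta_0^2+e^{-H_0s}\gamma_0 .
\end{equation}
Here $\gamma_0$ is a metric on $\Sigma$, $\eta_0$ is a connection form with $d\eta_0=c\,dA_{\gamma_0}$ for a constant $c$, and one of the following holds.
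\begin{itemize}
\item \emph{AH (real hyperbolic) cusp}: $(E_0,H_0)=(1,2)$, $\gamma_0$ is flat, and $c=0$.
\item \emph{ACH (complex hyperbolic) cusp}: $(E_0,H_0)=(\sqrt2,\sqrt2)$, $\gamma_0$ is flat, and $c=\pm\sqrt2$.
\item \emph{$\Sigma_\ttg$-cusp}: $(E_0,H_0)=(\sqrt3,0)$, and $\gamma_0$ has curvature $-3$.
\end{itemize}
\end{definition}

An $\bS^1$-invariant conformal class on $P$ has a representative $g^\flat=(\eta^\flat)^2+g^\sharp$, with $g^\sharp$ a metric on $\Sigma$ and $\eta^\flat$ a connection form. Li and Liu \cite{LL} proved that for every $g^\sharp$ there is \emph{some} $\eta^\flat$ for which $[g^\flat]$ has a filling with a cusp. Their metrics are conformally K\"ahler, and $d\eta^\flat$ is read off from the solution of a Toda equation. We show that both pieces of data can be prescribed.

\begin{theorem}\label{thm:main}
Let $g^\flat$ be any smooth $\bS^1$-invariant metric on $P$. Then $(0,\infty)\times P$ carries a complete $\bS^1$-invariant Einstein metric with one PE end, whose conformal infinity is $[g^\flat]$, and one cusp. The cusp is AH if $P=T^3$, ACH if $P$ is a nontrivial bundle over $T^2$, and a $\Sigma_\ttg$-cusp if $\ttg\ge2$.
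\end{theorem}

The proof also works equivariantly, and gives a statement that does not refer to a bundle.

\begin{theorem}\label{thm:aspherical}
Let $N$ be a closed aspherical 3-manifold. Every smooth conformal class on $N$ with a nonzero conformal Killing field is the conformal infinity of a complete Einstein metric on $(0,\infty)\times N$ whose other end is a finite quotient of a cusp.
\end{theorem}

Asphericity is necessary, because cusps are aspherical. When $\eta^\flat$ is flat our metric is static (Lemma \ref{lem:gradient}). So for every $g^\sharp$ we also obtain a static vacuum spacetime with conformal infinity $-dt^2+g^\sharp$. We do not claim that the fillings are unique or conformally K\"ahler.

There are two lines of earlier work on filling large boundary data. The Toda constructions \cite{LL0,LL,CL} allow negative Yamabe type but determine the conformal class only implicitly. The continuity method of Anderson \cite{An} and Anderson--Chru\'sciel--Delay \cite{ACD} prescribes the class but assumes nonnegative scalar curvature. Building on Chang--Ge \cite{CG}, Mazurowski--Wang--Yao--Zhou \cite{MWYZ} and Loren \cite{Lo} have recently carried out this method for Yamabe-positive classes on $S^3$. The classes in Theorem \ref{thm:main} all have negative Yamabe constant, apart from the flat ones.

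We use a degree argument in the manner of \cite{An}, and the main task is compactness. The circle action gives a universal curvature bound. A local form of the volume inequality of Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS} controls the PE end. The difficulty lies at the other end, where a limit could acquire further ends or a degenerating cross-section. We exclude further ends by the topological censorship argument of Galloway--Schleich--Witt--Woolgar \cite{GSWW}. We exclude degeneration by a divergence identity of Israel--Robinson type and by the Gauss--Bonnet formula on the base of a collapsed region.

Section \ref{sec:background} contains the reduced equations, and Section \ref{sec:models} their simplest solutions. Section \ref{sec:estimates} gives the a priori estimates and Section \ref{sec:asymptotics} the asymptotics of limits. The theorems are proved in Section \ref{sec:solve}.

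\subsection*{Conventions}
The constants $C,c,\delta>0$ may change from line to line, and $O(x^\infty)$ means $O(x^k)$ for all $k$. A surface with unit normal $\nu$ has second fundamental form $A$, with trace $H$ and trace-free part $\mathring A$. We write $Z_\nu$ and $Z^T$ for the normal and tangential parts of a vector.

\section{Background}\label{sec:background}

\subsection{The reduced equations}
Let $\cK$ generate the circle action and write $h=V^2\eta^2+g$, where $\eta(\cK)=1$ and $g$ is a metric on the quotient $Y$. Set
\[
u=\log V,\qquad E=du,\qquad F=d\eta,\qquad B=\tfrac12V{*F}.
\]
The Einstein equation is equivalent to the following system on $(Y,g)$:
\begin{equation}\label{eq:reduced}
\begin{gathered}
\Delta_hu=\divv E+|E|^2=3+2|B|^2,\qquad \divv(B/V)=0,\qquad d(V^2B)=0,\\
\Ric_g=-3g+\nabla E+E\otimes E+2(|B|^2g-B\otimes B).
\end{gathered}
\end{equation}

A \emph{boundary datum} is a pair $(g^\sharp,F^\sharp)$ consisting of a metric and a 2-form on $\Sigma$. Its \emph{flux} $\Phi=\int_\Sigma F^\sharp$ may be any real number. A \emph{filling} is a solution on $Y=(0,\infty)\times\Sigma$ with the following properties:
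\begin{itemize}
\item $V^{-1}$ is a smooth defining function for $\{0\}\times\Sigma$;
\item $V^{-2}g$ and $F$ extend smoothly to $\{0\}\times\Sigma$, where they restrict to $g^\sharp$ and $F^\sharp$;
\item the other end is a cusp, in invariant coordinates.
\end{itemize}

A filling defines a metric on a circle bundle for each period $\mathfrak p$ of $\cK$ with $\Phi\in\mathfrak p\mathbb Z$. Adding a closed 1-form to $\eta$, we can give it any boundary value with curvature $F^\sharp$. Thus Theorem \ref{thm:main} says that every boundary datum has a filling. The universal cover $\widetilde M=\widetilde Y\times\bR$ does not depend on $\mathfrak p$. Invariant tensors are collections of tensors on $Y$, so they can be compared for different fluxes.

The periods of $V^2B$ vanish, as one sees on the cusp. Hence $2V^2B=d\psi$ for a function $\psi$, and we normalize it so that $\psi=O(V^2)$ on the cusp.

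\subsection{Some identities}
Put $\alpha_\pm=E\pm B$, $\mu_\pm=V|\alpha_\pm|$ and $n_\pm=\alpha_\pm/|\alpha_\pm|$. Contraction with $\cK/V$ identifies the invariant sections of $\Lambda^\pm$ with vector fields on $Y$. With a suitable normalization and orientation, $(\nabla\cK)^\pm$ becomes $V\alpha_\pm$, and the Levi-Civita connection becomes
\[
D^\pm_ZZ'=\nabla_ZZ'\pm\langle Z,Z'\rangle B\mp\langle B,Z'\rangle Z .
\]
The curvature operator on $\Lambda^\pm$ is $-T_\pm$, where $T_\pm=I-W^\pm$ is symmetric with trace $3$. Define
\[
X_\pm=V^{-1}(\nabla\mu_\pm\mp2\mu_\pm B).
\]
We omit the subscript when a formula holds for both signs.

\begin{lemma}
We have
\begin{equation}\label{eq:Killing}
D_Z(V\alpha)=VTZ,\qquad \Delta_h\mu^2=2V^2|T|^2+4V^2\langle T\alpha,\alpha\rangle .
\end{equation}
The distribution $\divv X$ is a nonnegative measure, and where $\alpha\ne0$,
\begin{equation}\label{eq:divX}
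X=Tn\mp2|\alpha|B,\qquad \divv X=\frac{|T|^2-|Tn|^2}{|\alpha|}=|\alpha||Dn|^2 .
\end{equation}
If $n'$ is a unit vector field along a closed oriented surface $S$, then the Euler number $e(n')$ of the plane bundle $n'^\perp$ satisfies
\begin{equation}\label{eq:GB}
2\pi e(n')=\int_S\langle-T\nu\pm2B_\nu\alpha,n'\rangle+\langle n',D_1n'\times D_2n'\rangle .
\end{equation}
Where $n'=n$, the first term of the integrand is $-X_\nu$.
\end{lemma}

\begin{proof}
The first formula is the Killing identity $\nabla_Z\nabla\cK=R(Z,\cK)$. Since $\delta W^\pm=0$, it gives $\Delta_h(V\alpha)=2T(V\alpha)$, and hence the second formula. Now \eqref{eq:divX} follows from $\nabla\mu=VTn$ and $\divv(B/V)=0$. The same computation for $(\mu^2+\epsilon)^{1/2}$ gives positivity across the zeros of $\mu$.

The curvature of $D$ on the plane $\nu^\perp$ is the curvature of $\Lambda^\pm$ corrected by $F\otimes(\nabla\cK)^\pm$. As a vector it equals $-T\nu\pm2B_\nu\alpha$, and \eqref{eq:GB} is the Chern--Weil formula.
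\end{proof}

We call $V^{-2}g$ the \emph{optical metric}. Consider a family of surfaces that are equidistant for it, so that they move with speed $V$ in $g$. Along a normal geodesic, let $R^2$ be their $g$-area element, and put $d\lambda=V\,ds$, where $s$ is $g$-arclength. The variation formula for $H$ and \eqref{eq:reduced} give the Raychaudhuri equation
\begin{equation}\label{eq:Ray}
R_{\lambda\lambda}=-V^{-2}\bigl(\tfrac12|\mathring A|^2+|B|^2+|B^T|^2\bigr)R\le0 .
\end{equation}

\subsection{Collapse}\label{sec:collapse}
We use the theory of collapse with bounded curvature \cite{CFG} in the following form. Consider complete noncompact oriented solutions on which $E$, $B$ and $\Rm_g$ are uniformly bounded with all derivatives. Write $v(p)=\operatorname{Vol}_gB_1(p)$.

\smallskip
(C1) Normalize $V(p_i)=1$. A pointed sequence subconverges, on local covers, to a smooth solution. The Gromov--Hausdorff limit is locally its quotient by isometries that preserve $V$ and $\psi$. The \emph{dimension} of the limit is that of this quotient. A 1-dimensional limit is locally $\bR^2$-invariant, and its quotient is a line or a half-line. The endpoint of a half-line is a mirror or an axis, and an axis comes from the core of a solid torus.

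\smallskip
(C2) Suppose that no divergent sequence in some region has a 1-dimensional limit. Then, outside a compact set, the sufficiently thin part of the region is Seifert fibred. The length $\ell$ of the regular fibres is comparable to $v$. Their unit tangent field and $d\log\ell$ are bounded with all derivatives. Consequently, averaging along the fibres changes a tensor with bounded derivatives by $O(\ell^\infty)$.

\section{Model solutions and their geometries}\label{sec:models}

\subsection{The product}
The quantity
\[
\ee=|B|+\bigl||E|^2-3\bigr|+|\nabla E|
\]
measures the distance from $\bH^2\times\bH^2$ with $\cK$ parabolic in one factor. Where $\ee$ is small, the level sets of $u$ have $|A|=O(\ee)$ and Gauss curvature $-3+O(\ee)$.

\begin{lemma}\label{lem:product}
If $\divv X_+=\divv X_-=0$ on a limit as in \textup{(C1)}, then $\ee=0$.
\end{lemma}

\begin{proof}
The functions $\mu_\pm\ge0$ solve linear elliptic equations. They do not vanish identically, since $\tr T=3$, so they are positive. By \eqref{eq:divX} both $n_\pm$ are parallel. Hence $h$ is K\"ahler for both orientations, and is locally $\bH^2\times\bH^2$.

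Extend $\cK=(\cK_1,\cK_2)$ to the whole product. By completeness, the inequalities $0<\mu_\pm\le CV$ hold everywhere on it. The functions $\mu_\pm$ are the sum and the absolute difference of the rotation rates of $\cK_1$ and $\cK_2$. The rotation rate of a nonzero Killing field on $\bH^2$ takes all large values, so one of the two fields is zero. The other has no zero and its rotation rate has no zero, so it is parabolic.
\end{proof}

\subsection{Flat cross-sections}
Suppose that $g$, $V$ and $\psi$ are $\bR^2$-invariant. Then $E$ and $B$ are normal to the orbits, and we regard them as scalars. With $'$ denoting the unit normal derivative, \eqref{eq:reduced} gives
\begin{equation}\label{eq:ODE}
A'=(3-2B^2)I-(E+H)A,\qquad B'=(E-H)B,\qquad B^2+EH+\det A=3 .
\end{equation}

\begin{lemma}\label{lem:flat}
A complete solution of this kind on $\bR\times\bR^2$, with $E$, $B$ and $\Rm_g$ bounded, has the form
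\begin{equation}\label{eq:model}
g=\frac{d\lambda^2}{V^2}+(a\lambda^2+2b\lambda)(dx^2+dy^2),\qquad V^2=\lambda^2\,\frac{a\lambda+4b}{a\lambda+2b},\qquad F=\pm2b\,dx\wedge dy,
\end{equation}
where $\lambda>0$, and the constants $a,b\ge0$ are not both zero.
\end{lemma}

\begin{proof}
By Riccati comparison, $A$ is bounded. If $\lambda$ ranged over $\bR$, then \eqref{eq:Ray} would force $A=0$ and $B=0$, contrary to \eqref{eq:ODE}. So we may assume that one end is $\lambda\to0^+$. There $V=O(\lambda)$ and $R$ is bounded. Since $VR^2\mathring A$ is parallel along normal geodesics, $\mathring A=0$.

Now \eqref{eq:Ray} reads $R_{\lambda\lambda}=-b^2R^{-3}$. So $R^2$ is a polynomial of degree at most two with discriminant $4b^2$. The last equation of \eqref{eq:ODE} forces $R(0)=0$. That equation is then a linear ODE for $V^2$, whose only solution of size $O(\lambda^2)$ is the stated one. Completeness gives $a\ge0$.
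\end{proof}

The pointed solutions \eqref{eq:model} form a compact family with parameter $\zeta=2+a\lambda/b\in[2,\infty]$. The endpoints are complex and real hyperbolic space, and the metric joining them is the one studied by Cort\'es--Saha \cite{CoS}. Direct computation gives the following properties.
\begin{itemize}
\item $E\ge c_0$ and $A\ge c_0$ for a constant $c_0>0$.
\item $B^2=(\zeta+2)/\zeta^3$, and $H>E$ unless $\zeta=2$.
\item One of $T_\pm$ is $I$, and the other has eigenvalues $1+16\zeta^{-3}$, $1-8\zeta^{-3}$, $1-8\zeta^{-3}$. Hence $\sec_h\le-\frac12$.
\end{itemize}

\subsection{Hyperbolic cross-sections}
If $g^\sharp$ has curvature $-1$, then $(g^\sharp,0)$ is filled by the extremal Kottler solution
\begin{equation}\label{eq:Kottler}
g=\frac{d\varrho^2}{V^2}+\varrho^2g^\sharp,\qquad V^2=\varrho^2-1+\frac{2}{3\sqrt3\,\varrho},\qquad F=0,\qquad \varrho>\frac1{\sqrt3}.
\end{equation}
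The eigenvalues of $T_\pm$ are $1+2\theta$, $1-\theta$, $1-\theta$, where $\theta=(\sqrt3\varrho)^{-3}$. Hence $\sec_h<0$.

\section{A priori estimates}\label{sec:estimates}

In this section the boundary datum ranges over a compact set in the $C^\infty$ topology. Constants depend only on this set.

\begin{lemma}\label{lem:curvature}
Every filling satisfies $|\nabla^k\Rm_h|\le C_k$.
\end{lemma}

\begin{proof}
Cheeger and Tian \cite{CT} proved that on a complete Einstein 4-manifold, $\int_{B_1(p)}|\Rm|^2\le\epsilon$ implies $|\Rm|(p)\le C$. Here $\epsilon$ and $C$ are universal, and no lower volume bound is assumed. The hypothesis holds at any given point once the period $\mathfrak p$ is small enough. Derivative bounds follow by elliptic regularity.
\end{proof}

\subsection{The Poincar\'e--Einstein end}
Near the boundary we have the normal form
\[
h=r^{-2}(dr^2+g_r),\qquad g_r=g^\flat+r^2g_{(2)}+O(r^3),
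\]
where $g_{(2)}$ is determined by $g^\flat$. Put $\bar h=r^{-2}(dr^2+g^\flat+r^2g_{(2)})$ and $L=\nabla^*\nabla-2\mathring R$. We use two known facts, both of which concern only a collar.
\begin{itemize}
\item For $0<\beta<3$, a tensor $k\in r^\beta C^{2,1/2}$ supported near the boundary satisfies $\|r^{-\beta}k\|_{2,1/2}\le C\|r^{-\beta}Lk\|_{0,1/2}$. If $\frac32<\beta<3$, $k\in L^2$ and $Lk\in r^\beta C^{0,1/2}$, then $k\in r^\beta C^{2,1/2}$ \cite{Lee}.
\item A 4-dimensional Einstein metric with a $C^2$ compactification and smooth conformal infinity has a smooth compactification in normal form \cite{CDLS}.
\end{itemize}

\begin{proposition}\label{prop:collar}
There is $r_0>0$ such that every filling has a collar $\mathcal C=\{r\le r_0\}$, with invariant coordinates, on which $|\nabla^k(h-\bar h)|\le C_kr^{11/4}$.
\end{proposition}

Step 1 below localizes the argument of \cite{DJ,LQS}, as do the Liouville theorems of \cite{CG,MWYZ,Lo}. Its distributional form appears in \cite{MWYZ}.

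\begin{proof}
\emph{Step 1. If $p_j$ lie in the normal collars of a sequence of fillings and $r(p_j)\to0$, then $|W|(p_j)\to0$.}

Fix $p\in\widetilde M$ and put $z=d(p,\cdot)+\log r$. Very near the boundary, $r$ decreases along geodesics from $p$, and their tangential momentum changes by a bounded factor. Hence $|d_xz|$ is bounded and $z_r/r=\frac12|d_xz|^2+O(r^2)$. The constants here may depend on $p$ and $h$. The distributional inequality $\Delta d\le3\coth d$ becomes
\[
\Delta_{g_r}z-\tfrac12|d_xz|^2+r\partial_r(z_r/r)+\tfrac14\operatorname{scal}_{g^\flat}\le6e^{-2z}+O(r).
\]
Multiply by $e^{-z/2}$ and average with respect to $dr/r$ over $[\epsilon^2,\epsilon]$. The third term disappears as $\epsilon\to0$. So the bounded function $\phi=e^{-z/2}|_{r=0}$ satisfies
\[
-8\Delta\phi+\operatorname{scal}_{g^\flat}\phi\le24\phi^5 .
\]
Let $\Theta(p)\le1$ be the limit, as $t\to\infty$, of the ratio of $\operatorname{Vol}B_t(p)$ to its value in $\bH^4$. Integrating the volume form over $\{r>e^{z-t}\}$ gives $8\int\phi^6\le|S^3|\,\Theta(p)$.

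For the points $p_j$ we have $\sup\phi_j\ge r(p_j)^{-1/2}\to\infty$. Rescale the boundary about a point where the supremum is almost attained, so that it becomes $1$. By the Caccioppoli and mean value inequalities, a subsequence converges in $L^2_{\rm loc}$ to a nonzero $\phi\in L^6(\bR^3)$ with $-\Delta\phi\le3\phi^5$. The sharp Sobolev inequality gives $8\int\phi^6\ge|S^3|$. Hence $\Theta(p_j)\to1$. By Lemma \ref{lem:curvature} and Bishop--Gromov rigidity, $(\widetilde M_j,p_j)$ converges smoothly to $\bH^4$.

\smallskip
\emph{Step 2. There is $\delta_1>0$ with the following property. If the normal form exists for $r\le r_1\le\delta_1$, and $|g_r-g^\flat|+|r\partial_rg_r|\le\delta_1$ there, then in suitable coordinates $|\nabla^k(h-\bar h)|\le C_k(r/r_1)^{11/4}$ for $r\le r_1/4$.}

The identity map between $h$ and $\bar h$ is almost an isometry, and both metrics have bounded geometry on $\widetilde M$. Mollify it equivariantly, leaving it unchanged very near the boundary. This makes $h-\bar h$ small in $C^4$.

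By the maximum principle, $\nabla^*\nabla+3$ with Dirichlet condition on $\{r=r_1/2\}$ is invertible, both without weight and with weight $r^{11/4}$. So the map can be perturbed to a harmonic one. In this gauge $k=h-\bar h$ is small in $C^3$, has finite weighted norm, and solves $Lk=O(r^3)+Q(k)$ with $Q$ quadratic. Apply the weighted estimate to a cutoff of $k$ and absorb $Q$. Schauder estimates give the higher derivatives.

\smallskip
\emph{Step 3.} Let $r_1$ be maximal in Step 2, and suppose that $r_1\to0$ along a sequence. Steps 1 and 2 give $|W|\le o(1)(r/r_1)^{5/2}$ for $r\le r_1$. The tensor $U=-\frac12rg_r^{-1}\partial_rg_r$ satisfies the Riccati equation
\[
\partial_r(r^{-2}U)=r^{-3}\bigl(U^2+O(|W|)\bigr),\qquad r^{-2}U|_{r=0}=-g_{(2)} .
\]
Thus $|U|\le o(1)(r/r_1)^2$ and $|g_r-g^\flat|=o(1)$, and there are no focal points up to $r_1$. The outward derivative of $u$ along a normal geodesic is $1+o(1)$, so two such geodesics cannot meet head-on. Hence the hypothesis of Step 2 holds beyond $r_1$, a contradiction.
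\end{proof}

\subsection{The Killing field}

\begin{lemma}\label{lem:gradient}
Outside $\mathcal C$ we have $V\le Ce^{-\frac34d(\cdot,\mathcal C)}$. The tensors $E$, $B$ and $\Rm_g$ are uniformly bounded with all derivatives. If $F^\sharp=0$, then $F=0$.
\end{lemma}

\begin{proof}
We have $\Delta_hu\ge3$ and $\Delta_h\log\cosh d(p,\cdot)\le4$. The maximum principle gives $V\le C$ outside $\mathcal C$, and
\begin{equation}\label{eq:uphill}
\sup_{B_t(p)}V\ge V(p)\cosh^{3/4}t .
\end{equation}
This proves the first claim. Next, test $\divv(B/V)=0$ against bounded increasing Lipschitz functions of $\psi$ that vanish at $0$. The cusp contributes nothing, and the coarea formula gives
\begin{equation}\label{eq:flux}
\int_{\{\psi=c\}}|F|\le\int_\Sigma|F^\sharp|\qquad\text{for almost every }c .
\end{equation}
This proves the last claim.

By \eqref{eq:Killing}, \eqref{eq:reduced} and Lemma \ref{lem:curvature}, it remains to bound $|E|+|B|$. Suppose that its supremum $\Lambda_j$ tends to infinity and is almost attained at $p_j$. Then $p_j\notin\mathcal C$. Note that $|\nabla\cK|(p)\le C\sup_{B_1(p)}V$.

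Suppose first that $d(p_j,\mathcal C)$ stays bounded. Then $(\widetilde M_j,p_j)$ subconverges to a complete manifold with a Killing field that has a zero. Its flow lies in a compact group, so all its orbits are recurrent. This is false in the collar.

So $d(p_j,\mathcal C)\to\infty$, and $\Lambda_jV(p_j)\to0$. Multiply lengths by $\Lambda_j$ and normalize $V(p_j)=1$. The pullbacks by $\exp_{p_j}$ converge to flat $\bR^4$ with a Killing field that has no zero and is not parallel. This field is a screw motion $c_1\partial_{x_3}+c_2(x_1\partial_{x_2}-x_2\partial_{x_1})$ with $c_1c_2\ne0$.

On the quotient, $\psi$ is a nonconstant affine function of $x_4$, and $V$ has a unique, nondegenerate minimum on each level set of $\psi$. A local deck transformation of $Y_j$ with small displacement preserves $V$ and $\psi$. It therefore fixes such a minimum and is trivial. Hence the rescaled $Y_j$ do not collapse. Scaling back, the left side of \eqref{eq:flux} is at least $c/(\Lambda_jV(p_j))$ for an interval of values of $\psi$. This is a contradiction.
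\end{proof}

Now let $Y_j$ be fillings of a convergent sequence of boundary data. With base points in the collars, a subsequence converges smoothly to a complete solution $Y=Y_\infty$. It has a PE end with the limiting datum, and $V\to0$ along all its other ends.

\subsection{Topology}
Let $\tau$ be the optical distance from the boundary $\Sigma$. Outside $\mathcal C$,
\begin{equation}\label{eq:tau}
c/V\le\tau\le C/V .
\end{equation}
The lower bound holds because the optical gradient of $1/V$ has norm $|E|$. The upper bound follows by iterating \eqref{eq:uphill}.

\begin{lemma}\label{lem:censorship}
The following hold in each $Y_j$, $j\le\infty$, for almost all $t<t'$.
\begin{enumerate}
\item The inclusion induces $\pi_1\Sigma\cong\pi_1Y_j$. Each component of $\{\tau\ge t\}$ and of $\{t\le\tau\le t'\}$ is $\pi_1$-injective.
\item Exactly one component of $\{\tau\ge t\}$ is not simply connected. This \emph{main component} is noncompact and carries $\pi_1\Sigma$.
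\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_t=\{\tau<t\}$. The map $\pi_1\Sigma\to\pi_1U_t$ is injective, because $\overline U_t$ embeds in a filling. Suppose that it is not onto. Subdividing a loop and joining its vertices to $\Sigma$, we find a path of length less than $2t$ that is nontrivial in $\pi_1(U_t,\Sigma)$. Shorter paths with ends on $\Sigma$ stay in a compact subset of $U_t$, so there is a shortest nontrivial one.

This path is an optical geodesic, orthogonal to $\Sigma$ and without interior focal points. Along it $\lambda$ ranges over $\bR$, while $R>0$ and $R\to\infty$ as $\lambda\to-\infty$. This contradicts \eqref{eq:Ray}.

By Sard's theorem for the distance from a smooth submanifold \cite{Ri}, $\overline U_t$ is a compact manifold with boundary for almost every $t$. If one boundary surface of a compact 3-manifold has positive genus and induces an isomorphism on $\pi_1$, then the manifold is a product, up to connected sum with balls and homotopy spheres \cite[Theorem 10.2]{He}. So $\{\tau=t\}$ consists of spheres and one surface homotopic to $\Sigma$. That surface is not null-homologous. Both claims now follow from van Kampen's theorem.
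\end{proof}

\section{Asymptotics of the limit}\label{sec:asymptotics}

We keep the sequence $Y_j\to Y$ of the last section.

\begin{theorem}\label{thm:compact}
The limit $Y$ is a filling. If $\Sigma=T^2$, assume further that the fluxes all vanish or that their limit is nonzero. Then for some $u_0$ and all large $j\le\infty$ there are coordinates over $\{u\le u_0\}$, converging on compact sets, in which
\[
|\nabla^k(h_j-h_{0,j})|\le C_kV^\delta .
\]
Here $\delta>0$ is universal, and the $h_{0,j}$ are models \eqref{eq:cusp} whose data $(\eta_0,\gamma_0)$ converge smoothly.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Toral ends}

\begin{lemma}\label{lem:toral}
Let $p_i\in Y_{j_i}$, $j_i\le\infty$, satisfy $V(p_i)\to0$. If the limit at $p_i$ is 1-dimensional, it is one of the solutions \eqref{eq:model}.
\end{lemma}

\begin{proof}
If the quotient is a line, use Lemma \ref{lem:flat}. A mirror would unfold to a solution \eqref{eq:model} with a zero of $E$, which is impossible. If there is an axis, then $V$ increases to infinity away from it, by \eqref{eq:reduced} and \eqref{eq:uphill}. By \eqref{eq:tau}, some component of a set $\{\tau\ge t\}$ then lies in a solid torus and contains its core. This component is compact and not simply connected, contrary to Lemma \ref{lem:censorship}.
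\end{proof}

Let $S$ be a component of a sufficiently low level set of $u$. Suppose that $S$ has sufficiently small diameter and that $|E|\ge c_0/4$ on it. By Lemma \ref{lem:toral}, $S$ is a torus on which $|E|\ge c_0/2$ and $A\ge c_0/2$. The downward gradient flow of $u$ therefore shrinks $S$ exponentially and preserves these conditions. It sweeps out an end $T^2\times[0,\infty)$, which we call \emph{toral}.

A toral end contains the main component of $\{\tau\ge t\}$ for large $t$. So there is at most one, and if there is one then $\Sigma=T^2$. Let $Y'$ be $Y\setminus\mathcal C$ with the toral end removed, if there is one. No divergent sequence in $Y'$ has a 1-dimensional limit, so (C2) applies to $Y'$.

\subsection{There is only one further end}
Consider the measure $\mm=\divv X_++\divv X_-$. The fields $X_\pm$ are bounded, and the areas of the cross-sections of a cusp tend to $\frac{4\pi}3(\ttg-1)$. Hence $\mm(Y_j\setminus\mathcal C)\le C$, and the same holds for $Y$.

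By Lemma \ref{lem:product} and (C1), for each $\epsilon>0$ there is $\rho$ such that
\begin{equation}\label{eq:gap}
\ee(p)\ge\epsilon\quad\Longrightarrow\quad \mm(B_\rho(p))\ge v(p)/\rho .
\end{equation}
Indeed, the local covers have at most $C/v$ sheets, so along a sequence of counterexamples the lifted measures would tend to zero. In particular, $\ee\to0$ along the divergent sequences in $Y'$ that do not collapse.

\begin{lemma}\label{lem:essential}
If $p\in Y'$ and $V(p)$ is small, then $p$ lies in the main component of $\{\tau\ge t_1\}$ for some $t_1\ge c/V(p)$. If $\ell(p)$ is also small, the fibres near $p$ are essential in $Y$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon_0$. Let $\bar u$ be obtained from $u$ by averaging along the fibres on $\{\ell\le\epsilon_0\}$, with a cutoff. Put $t=\bar u(p)$. By \eqref{eq:tau} there is a compact slab $\Omega=\{|\bar u-t|\le C_0\}$ in $Y'$, bounded by regular levels, such that within $Y'$
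\[
\{\bar u=t\}\subset\{t_1\le\tau\le t_2\}\subset\Omega .
\]

Let $\Omega_1$ be the union of the components of $\Omega\cap\{\ell\le\epsilon_0\}$ that meet $\{\ell\le\epsilon_0/2\}$. These are Seifert manifolds with nonempty boundary, so their fibres are essential in them. On large balls about points outside $\Omega_1$, the solution is close to the product of a line and a hyperbolic surface. The frontier of $\Omega_1$ lies over the cusps and collars of that surface. It therefore consists of fibred annuli transverse to the levels of $\bar u$.

The closure of $\Omega\setminus\Omega_1$ is thus a product $S\times I$. The surface $S$ is negatively curved, and each of its boundary circles has total curvature $O(\epsilon_0)$. By Gauss--Bonnet, no component of $S$ is a disc or a sphere. So the annuli are incompressible on both sides, and all the pieces are $\pi_1$-injective in $\Omega$.

It follows that $p$ lies on a loop in $\{\bar u=t\}$ which is essential in $\Omega$, and in $\Omega_1$ the fibres are such loops. Now apply Lemma \ref{lem:censorship}.
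\end{proof}

Thus $Y$ has exactly one end besides the PE end. In the next two subsections we assume that it is not toral. In a closed orientable surface group no nontrivial element is conjugate to its inverse. So the short fibres can be oriented, and we let $e$ be their unit tangent field.

\subsection{Decay of the measure}

\begin{lemma}\label{lem:decay}
The function $m(t)=\mm(\{u<t\})$ is $O(e^{\gamma t})$ as $t\to-\infty$, for some $\gamma>0$.
\end{lemma}

\begin{proof}
Let $G_\pm=\{|\alpha_\pm|\le\frac32\}$. On these sets $\ee\ge c$, so $\ell\to0$ along them by \eqref{eq:gap}. Since $du$ and $d\psi$ have zero integral over the fibres, also $\langle\alpha_\pm,e\rangle\to0$ there. Take a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. Normalizing $\alpha_\pm+\chi(|\alpha_\pm|)e$ gives a smooth unit field $n'_\pm$ on the end. It has bounded derivative and equals $n_\pm$ off $G_\pm$.

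Apply \eqref{eq:GB} to the regular level sets of $u$. The Euler numbers do not depend on the level, and the flux of $X_++X_-$ is $m(t)$ plus a constant. So for some constant $c_1$,
\[
|m(t)-c_1|\le C\sum_\pm\int_{\{u=t\}}\bigl(|Dn'_\pm|^2+1_{G_\pm}\bigr).
\]
Integrate over a unit interval of $t$. Use \eqref{eq:divX} off $G_\pm$, and \eqref{eq:gap} with a covering by unit balls on $G_\pm$. The integral of the right side is then at most $C(m(t+\rho)-m(t-\rho))$, for some fixed $\rho$. Letting $t\to-\infty$ shows that $c_1=0$. Hence $(C+1)\,m(t-\rho)\le C\,m(t+\rho)$, and iteration finishes the proof.
\end{proof}

\subsection{The cross-section does not degenerate}

\begin{proposition}\label{prop:neck}
We have $\ee\to0$ along the end.
\end{proposition}

\begin{proof}
Put $\epsilon=\gamma/4$. By Lemma \ref{lem:decay} and \eqref{eq:gap}, $\ee\to0$ outside $\{\ell\le V^{2\epsilon}\}$. On $\{\ell\le V^{\epsilon/2}\}$ we replace $g$, $u$ and $B$ by their averages along the fibres. These solve \eqref{eq:reduced} up to $O(V^\infty)$, and $B(e)=O(V^\infty)$. Put $w=\log\ell$ and, for a low regular value $u_0$,
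\[
N=\{w\le\epsilon u\}\cap\{u\le u_0\}.
\]
It suffices to show that $N$ is compact. Suppose that it is not.

\smallskip
\emph{Step 1: the shape of $N$.} Call the components of the curve $\{w=\epsilon u\}$ in the base of $N$ its \emph{sides}. A limit along the sides is $\bR\times\bH^2$, and $\ell$ is the norm of a nowhere vanishing Killing field on $\bH^2$. So the base is a Euclidean plane with $u=\sqrt3x$, on which $\ell$ is proportional to $e^{\sqrt3y}$ or to $\cosh\sqrt3y$.

Hence all critical points of $u$ on the sides are strict minima. Every side therefore starts on $\{u=u_0\}$, and there are finitely many. After lowering $u_0$, they are all rays on which $u$ is monotone. The second kind of limit cannot occur along such a ray. So the geodesic curvature $\kappa$ and outward normal $\nu$ of a side satisfy
\begin{equation}\label{eq:sides}
\kappa\to0,\qquad \partial_\nu u\to-\sqrt3\,\epsilon\,(1+\epsilon^2)^{-1/2}.
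\end{equation}

Compact subsets of $Y$ embed in $\bR\times\Sigma$, where every closed surface separates. So the base of $N$ is planar. Each of its components has at most one cone point. Otherwise a disc with two cone points would give a compact piece whose boundary torus compresses only to the outside. That piece would lie in a ball, contrary to Lemma \ref{lem:essential}.

An end of $N$ that contains no side is an end of $Y$, so the base has finitely many ends. We can therefore choose an end $Q$ of the base that is either a half-strip between two sides, or a half-cylinder lying under the whole end of $Y$.

\smallskip
\emph{Step 2: the fibration is almost flat.} Write $g=\ell^2\theta^2+g_Q$. The mixed component of the last equation in \eqref{eq:reduced} says that the function $\omega=V\ell^3{*d\theta}$ satisfies $d\omega=O(V^\infty)$. Also $\omega\to0$ at infinity.

By Lemma \ref{lem:essential}, a point $p$ far out in $N$ is joined to infinity within $\{V\le CV(p)\}$. We can keep the path in $N$ by following a side once we meet one. By Lemma \ref{lem:gradient} and volume comparison, $\{|u-t|\le1\}$ is covered by $e^{C|t|}$ unit balls, so we may assume that the path has length $O(e^{C|t|})$ there. Integration gives $\omega=O(V^\infty)$. Volume comparison also gives $\ell\ge V^C$. Thus $d\theta=O(V^\infty)$ on $N$, and likewise on the balls $B_{c|u(p)|}(p)$ with $p\in N$.

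\smallskip
\emph{Step 3: gradient estimates.} On the base put $a=du$, $b=*B$, $c=dw$ and $f=u+w$. Let $K$ be the Gauss curvature and $\Delta_f=\Delta+\nabla f\cdot\nabla$. Up to errors $O(V^\infty)$, which we suppress, \eqref{eq:reduced} becomes
\begin{equation}\label{eq:2D}
\begin{gathered}
\Delta_fu=3+2|b|^2,\qquad \Delta_fw=3-2|b|^2,\qquad \divv b=-2\,a\cdot b,\qquad db=(a-c)\wedge b,\\
Kg_Q-\nabla^2f=-3g_Q+a\otimes a+2\,b\otimes b+c\otimes c .
\end{gathered}
\end{equation}
Taking the trace gives $K=|b|^2-a\cdot c$. With $q=|df|^2$ we get
\begin{equation}\label{eq:2Dlap}
\Delta f=6-q,\qquad \Delta u-K=3-|a|^2+|b|^2 .
\end{equation}

Introduce the matrix-valued form and the connection
\[
S=\begin{pmatrix}a&b\\b&c\end{pmatrix},\qquad \mathcal D=\nabla+\left[\begin{pmatrix}0&-b\\b&0\end{pmatrix},\ \cdot\ \right].
\]
Then \eqref{eq:2D} says that $\mathcal D_iS_j=\mathcal D_jS_i$, that $(\mathcal D_i+f_i)S_i=3I$, that the connection matrix has curvature $-[S_1,S_2]$, and that $K\delta_{ij}-f_{ij}=-3\delta_{ij}+\tr(S_iS_j)$. Hence
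\[
\Delta_fS_j=-3S_j+\tr(S_jS_k)S_k+[S_i,[S_i,S_j]] .
\]
Let $\sigma$ be the largest eigenvalue of $\Gamma=S_1^2+S_2^2$, so that $|a|^2+|b|^2\le\sigma$. At a given point, conjugate $S$ by a rotation to make $\Gamma$ diagonal with $\Gamma_{11}=\sigma$. Then $b\cdot(a+c)=0$, and expanding the last formula gives
\[
\tfrac12(\Delta_f\Gamma)_{11}\ge\sigma^2-3\sigma+(|b|^2-a\cdot c)^2+|(a-c)\wedge b|^2 .
\]
So $\Delta_f\sigma\ge2\sigma(\sigma-3)$ in the barrier sense. Since $\Delta_ff=6$ and $\tr S(\nabla f)=q$, the Bochner formula also gives $\Delta_fq\ge q(q-6)$.

Both $\sigma$ and $q$ are bounded. On the balls of Step 2, compare them with a multiple of $\cosh(\delta\,d(p,\cdot))$, for small $\delta$. This yields
\begin{equation}\label{eq:sharp}
|a|^2+|b|^2\le3+CV^\delta,\qquad q\le6+CV^\delta\qquad\text{on }Q .
\end{equation}

\smallskip
\emph{Step 4: area growth.} Let $0<\beta<1$. Multiply $\Delta f=6-q$ by the compactly supported function $\phi=(e^{\beta f}-\epsilon')_+$ and integrate over $Q$. The boundary terms are bounded as $\epsilon'\to0$, because $f$ decreases linearly along the sides. Hence
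\[
\int_Q\phi\,(6-q+\beta q-o(1))\le C .
\]
By \eqref{eq:sharp} the bracket exceeds $3\beta$ outside a compact set. Since $\ell\ge V^C$, we conclude that $\int_QV^\beta<\infty$ for every $\beta>0$.

\smallskip
\emph{Step 5: Gauss--Bonnet.} Consider $\hat g=V^2g_Q$. By Step 4 and the coarea formula, there are curves crossing the strip, or encircling the cylinder, that go to infinity and have $\hat g$-length tending to zero. Replace each by a $\hat g$-shortest such curve in the compact region that it bounds. The new curves still go to infinity, since such a curve meeting a fixed compact set has length bounded below.

The new curves are $C^{1,1}$ and cut off regions $Q_i$ that exhaust $Q$. By minimality, their $\hat g$-geodesic curvature as part of $\partial Q_i$ is nonpositive. The Gauss--Bonnet formula for $\hat g$ and \eqref{eq:2Dlap} give
\[
\int_{Q_i}(3-|a|^2+|b|^2)\le C+\int_{\text{sides}\,\cap\,Q_i}(\kappa+\partial_\nu u).
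\]
The left side is bounded below, by \eqref{eq:sharp} and Step 4. If $Q$ is a half-strip, the right side tends to $-\infty$ by \eqref{eq:sides}.

So $Q$ is a half-cylinder and the integral over $Q$ is finite. Unit balls in $Q$ have area bounded below, because no limit is 1-dimensional. With \eqref{eq:sharp} this gives $b\to0$ and $|a|^2\to3$. In any limit we then have $X_\pm=\sqrt3E$ and $\divv E=0$, so $\ee\to0$ by Lemma \ref{lem:product}. The low level sets of $u$ are then fibred tori of negative curvature, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compact}}
Let $'$ denote differentiation along $\nu=E/|E|$, which points away from the cusp.

\smallskip
\emph{Case 1: the end is not toral.} By Proposition \ref{prop:neck} the end is a product with a negatively curved cross-section. By Lemma \ref{lem:censorship} this cross-section has genus $\ttg$, so $\ttg\ge2$. Fix a small $\epsilon_1$, and choose $u_0$ with $\ee<\epsilon_1/2$ on $\{u\le u_0\}\subset Y$.

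We claim that $\ee<\epsilon_1$ on $\{u\le u_0\}\subset Y_j$ for large $j$. Otherwise let $u_j$ be the highest level below $u_0$ where this fails. Then $u_j\to-\infty$. On $\{u_j\le u\le u_0\}$ we have $|A|\le C\epsilon_1$, so $v\ge cV^{C\epsilon_1}$. The flux of $X_\pm$ through the cusp of $Y_j$ is $4\pi(\ttg-1)=-2\pi e(n_\pm)$. So \eqref{eq:GB} and \eqref{eq:divX} give
\[
m_j(t)\le\sum_\pm\int_{\{u=t\}}|Dn_\pm|^2\le2\,\frac{dm_j}{dt},\qquad u_j\le t\le u_0 .
\]
Thus $m_j(t)\le Ce^{t/2}$. This contradicts \eqref{eq:gap} at the level $u_j$, and proves the claim.

The bounds on $v$ and $m_j$ now hold on the whole end. By \eqref{eq:divX} and interpolation, $T_\pm=3n_\pm\otimes n_\pm+O(V^\delta)$. Put $z=|E|^2-3$. Then \eqref{eq:Killing} gives $\ee\le C(|B|+|z|+V^\delta)$ and
\[
B'=-\sqrt3\,B+O(\ee^2+V^\delta),\qquad z'=-2\sqrt3\,z+O(\ee^2+V^\delta).
\]
Integrating from the cusp gives $\ee=O(V^\delta)$, uniformly in $j$.

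\smallskip
\emph{Case 2: the end is toral.} The conditions defining a toral end are open and concern a single level set. So $Y_j$ has a toral end beginning at the same level, for large $j$. Its level tori have exponentially small diameter, and all derivatives of the geometry are bounded. Iterating the Poincar\'e inequality, we see that their Gauss curvature, the form $B^T=(d\psi)^T/2V^2$, and the tangential derivatives of $|E|$, $B_\nu$ and $A$ are $O(V^\infty)$.

Hence \eqref{eq:ODE} holds up to $O(V^\infty)$. Integrating its trace-free part from the cusp gives $\mathring A=O(V^\infty)$. Up to the same error,
\[
H'=3-3B^2-\tfrac34H^2,\qquad B'=(E-H)B,\qquad EH=3-B^2-\tfrac14H^2 .
\]
The mean of $B$ over a level torus is $\pm\Phi V/(2\operatorname{Area})$. If $\Phi=0$, it follows that $(E,H,B)=(1,2,0)+O(V^\infty)$.

Now let $\Phi$ be bounded away from zero. By Lemma \ref{lem:toral}, the solution is everywhere close to one of the models \eqref{eq:model}, and $|B|$ determines the parameter $\zeta$. Unless $\zeta$ is close to $2$, the mean of $B$ grows at a definite rate towards the cusp. Hence $(H,|B|)\to(\sqrt2,1/\sqrt2)$, uniformly in $j$. This is a hyperbolic fixed point of the system, with eigenvalues $\sqrt2$ and $-3\sqrt2$. So the convergence is exponential.

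\smallskip
In both cases $Y$ is diffeomorphic to $Y_j$, and $|E|-E_0$ and $A-\frac12H_0I$ are $O(V^\delta)$. By interpolation, so are their derivatives. Use $s=-u/E_0$ and the horizontal gradient flow of $u$ as coordinates, and integrate along the flow. The level metrics multiplied by $e^{H_0s}$ converge to a metric $\gamma_0$ of the required curvature. In Case 2, $\eta$ converges to a form $\eta_0$ with error $O(V^\infty)$. In Case 1, $V|\eta-\eta_0|=O(V^\delta)$ for any fixed connection $\eta_0$. All these estimates are uniform in $j$, so the limiting data converge. \qed

\section{Solving the boundary value problem}\label{sec:solve}

\subsection{The linearized equation}
Fix a filling $h$ and a small $\delta>0$. Let $\varpi$ be a positive weight equal to $V^{-5/2}$ on the PE end and to $V^\delta$ on the cusp. Let $\mathcal X^k$ be the space of invariant symmetric 2-tensors in $\varpi C^{k,1/2}(\widetilde M)$.

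Let $\mathcal T$ be a local slice for the cusp models. It consists of the flat metrics of fixed volume on $T^3$ in the AH case, and is an open piece of the Teichm\"uller space of $\Sigma$ otherwise. We regard its tangent vectors as tensors cut off to the cusp. Let $\mathcal H$ be the space of invariant solutions of $Lk=0$ in $L^2(Y,V\,d\mathrm{vol}_g)$. Its elements are trace-free and divergence-free. The next lemma parallels the analysis of hyperbolic cusps in \cite{Ba}.

\begin{lemma}\label{lem:Fredholm}
The operator $L:\mathcal X^2\oplus T\mathcal T\to\mathcal X^0$ has finite-dimensional kernel $\mathcal H$ and image $\mathcal H^\perp$. If $\sec_h<0$, then $\mathcal H=0$.
\end{lemma}

\begin{proof}
On the cusp, up to exponentially small terms,
\[
L=-\partial_s^2+(E_0+H_0)\partial_s+\mathcal A .
\]
In the two toral cases this refers to tensors that are constant on the cross-sections in a left-invariant frame. The operator $\mathcal A$ is as follows.
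\begin{itemize}
\item For an AH cusp, its eigenvalues are $0$, $4$ and $6$. The kernel consists of the trace-free tangential tensors.
\item For an ACH cusp, it is $6$ on multiples of $h$. Decompose $\Lambda^+\otimes\Lambda^-$ by the weights $i,j\in\{0,\pm1\}$ of the rotations about $n_\pm$, with $i$ on the K\"ahler side. The eigenvalues are $\frac12(3i-j)^2+6-6i^2-2j^2$. They are positive except for $i=j=\pm1$, where they vanish.
\item For a $\Sigma_\ttg$-cusp, it is $\nabla_\Sigma^*\nabla_\Sigma-6$ on trace-free tensors on $\Sigma$, with kernel the holomorphic quadratic differentials. On the other components it is $\nabla_\Sigma^*\nabla_\Sigma+3$ or $\nabla_\Sigma^*\nabla_\Sigma+6$.
\end{itemize}
In each case $\mathcal A\ge0$ and $\ker\mathcal A=T\mathcal T$.

Koiso's Weitzenb\"ock formula \cite{Ko} gives $\langle Lk,k\rangle\ge\int\langle(T_++T_-)k,k\rangle$ for trace-free $k$, viewed in $\Lambda^+\otimes\Lambda^-$. This proves the last claim. It also shows that $L$ is coercive on PE ends and toral cusps. On a $\Sigma_\ttg$-cusp, coercivity follows from $\mathcal A\ge0$ and Hardy's inequality. So $L$ is self-adjoint and Fredholm on $L^2$.

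It remains to show that $k\in L^2$ and $Lk\in\mathcal X^0$ imply $k\in\mathcal X^2\oplus T\mathcal T$. At the PE end this is the result of \cite{Lee} quoted above. On the cusp, a homogeneous mode of the model operator either decays, lies in $\ker\mathcal A$, or grows at least like $e^{(E_0+H_0)s}$. The growing modes are not in $L^2$. For a $\Sigma_\ttg$-cusp the claim follows by separation of variables on the cylindrical end of $Y$.

For a toral cusp, local estimates give $k=O(V^{-\beta})$ with two derivatives, for some $\beta$. Then $k$ differs from its cross-sectional average by $O(V^{1/2-\beta})$. The average solves the model ODE with a source that gains a fixed power of $V$, down to $V^\delta$. So $\beta$ can be lowered in finitely many steps, until only a term in $\ker\mathcal A$ and an error $O(V^\delta)$ remain.
\end{proof}

Let $\mathcal B$ be a finite-dimensional family of boundary metrics $g^\flat$ containing that of $h$. Choose a smooth family of invariant metrics $h_{\mathfrak b,\mathfrak t}$ through $h$, for $\mathfrak b\in\mathcal B$ and $\mathfrak t\in\mathcal T$. We require that $h_{\mathfrak b,\mathfrak t}=\bar h_{\mathfrak b}+O(r^3)$ at the PE end, and that $h_{\mathfrak b,\mathfrak t}$ be exponentially asymptotic to the cusp model $\mathfrak t$. By the maximum principle, $\nabla^*\nabla+3$ is invertible on vector fields with weight $\varpi$. So we may also arrange that $\partial_{\mathfrak t}h_{\mathfrak b,\mathfrak t}$ is in Bianchi gauge at $h$.

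Let $\Psi(\mathfrak b,\mathfrak t,k)\in\mathcal X^0$ be the Einstein--DeTurck operator with background $h_{\mathfrak b,\mathfrak t}$, applied to $h_{\mathfrak b,\mathfrak t}+k$. Its derivative in $(\mathfrak t,k)$ at $h$ is $\frac12L$. Its zeros near $h$ are Einstein metrics, by the Bianchi identity and the maximum principle. They are fillings by \cite{CDLS} and interior regularity.

\begin{lemma}\label{lem:transverse}
After finitely many variations of $g^\flat$ with fixed flux are added to $\mathcal B$, the derivative $d\Psi$ is onto at $h$.
\end{lemma}

\begin{proof}
Let $0\ne k\in\mathcal H$. Near the boundary, subtracting $\delta^*Z$ for a decaying invariant vector field $Z$ puts $k$ in normal gauge. It then has the form $r^{-2}(r^3k_{(3)}+\cdots)$, with $k_{(3)}$ invariant and trace-free. Biquard's unique continuation theorem \cite[Th\'eor\`eme 2]{Bi} says that if $k_{(3)}=0$, then $k=\delta^*Z$ near the boundary.

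In that case $Z$ continues analytically to an invariant solution of $\delta^*Z=k$ on $\widetilde M$. On the cusp, Killing transport along the gradient lines in $Y$ bounds the horizontal part of $Z$ by $e^{(H_0/2+o(1))s}$. The mixed component of $\delta^*Z=k$ gives the same bound for the vertical part. The cross-sections have volume $O(e^{-(E_0+H_0)s})$, so we may integrate by parts to get $\int|k|^2=\int\langle\delta k,Z\rangle=0$. This contradiction shows that $k_{(3)}\ne0$.

By Green's formula, the pairing of $k$ with $\partial_{\mathfrak b}\Psi$ is a nonzero multiple of $\int\langle\dot g^\flat,k_{(3)}\rangle$. So it suffices to add the variations $\dot g^\flat=k_{(3)}$, for $k\in\mathcal H$. We correct them by multiples of $g^\flat$ to keep $|\cK|=1$.
\end{proof}

Let $\mathcal M$ be the set of pairs consisting of a parameter $\mathfrak b\in\mathcal B$ and a filling of it, taken up to diffeomorphisms that fix the boundary. By analyticity, a filling is determined by $(g,V,F)$ in optical normal coordinates on a fixed collar. We give $\mathcal M$ the topology of locally uniform convergence of these data, which is metrizable. Let $\Pi:\mathcal M\to\mathcal B$ be the projection. If $\Sigma=T^2$, we assume that the flux vanishes either everywhere or nowhere on $\mathcal B$.

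\begin{proposition}\label{prop:manifold}
The map $\Pi$ is proper. Near a filling where $d\Psi$ is onto, $\mathcal M$ is a topological manifold of dimension $\dim\mathcal B$. Near a filling with $\mathcal H=0$, the map $\Pi$ is a local homeomorphism.
\end{proposition}

\begin{proof}
Properness follows from Proposition \ref{prop:collar} and Theorem \ref{thm:compact}. By Lemma \ref{lem:Fredholm} and the implicit function theorem, the other statements hold for $\Psi^{-1}(0)$ in place of $\mathcal M$. The natural map $\Psi^{-1}(0)\to\mathcal M$ is continuous. We check that near $h$ it is onto and one-to-one.

Let $h_j\to h$ in $\mathcal M$. Patch together the coordinates of Proposition \ref{prop:collar}, those of the smooth convergence, and those of Theorem \ref{thm:compact}. Diffeomorphisms tending to the identity bring the cusp models into $\mathcal T$. The uniform estimates have better weights than $\varpi$, so $h_j-h_{\mathfrak b_j,\mathfrak t_j}\to0$ in $\mathcal X^3$. Inverting $\nabla^*\nabla+3$ puts $h_j$ in DeTurck gauge. Hence $h_j$ is represented by zeros of $\Psi$ that tend to $h$.

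Suppose that two zeros near $h$ are related by an isometry $\phi$ that fixes the boundary. On a collar, $\phi$ is close to the identity because it matches the normal coordinates. Being an isometry, it is then close to the identity on compact sets. It is close on the cusp as well, because it matches the gradient flows of $u$. At infinity it identifies the two cusp models by a map close to the identity, so their parameters $\mathfrak t$ agree. Now $\phi$ and the identity are nearby harmonic maps into the same background. They coincide, because $\nabla^*\nabla+3$ is invertible on bounded vector fields.
\end{proof}

\subsection{Uniqueness for model data}

\begin{proposition}\label{prop:unique}
Each of the following boundary data has exactly one filling, and that filling has $\mathcal H=0$:
\begin{enumerate}
\item $g^\sharp$ flat and $F^\sharp=0$;
\item $g^\sharp$ of curvature $-1$ and $F^\sharp=0$;
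\item $g^\sharp$ flat and $F^\sharp=\pm2b\,dA_{g^\sharp}$, with $b>0$ sufficiently small.
\end{enumerate}
\end{proposition}

\begin{proof}
The solutions \eqref{eq:model} with $a=1$, and \eqref{eq:Kottler}, are negatively curved fillings of these data. So only uniqueness is at issue.

(1) By Cai--Galloway \cite{CaG}, a complete Einstein manifold with a PE end of zero Yamabe constant and a second end is a warped product $ds^2+e^{-2s}g_N$ with $g_N$ Ricci-flat. See also \cite[Section 6.3]{LL}.

(2) We first compare gradients, following Chru\'sciel--Simon \cite{CS}. By Lemma \ref{lem:gradient}, $B=0$. Let $\mathcal W$ be the function for which $|dV|^2=\mathcal W(V^2)$ in \eqref{eq:Kottler}. It satisfies $\mathcal W'=1+2\theta$, so $\mathcal W''<0$. On the given filling, $G=\mu^2-\mathcal W(V^2)$ tends to zero at both ends.

For $\mathcal L=V^{-2}(\Delta_h-2E\cdot\nabla)$ we have $\mathcal LV^2=6$ and $\mathcal L\mu^2=2|T|^2$. At a positive maximum of $G$ we would have $Tn=\mathcal W'n$, and hence
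\[
\mathcal LG\ge2\mathcal W'^2+(3-\mathcal W')^2-6\mathcal W'-4\mu^2\mathcal W''=-4\mathcal W''G>0 .
\]
So $G\le0$. If we define $\varrho$ as a function of $V$ by \eqref{eq:Kottler}, this says that $|d\varrho|\le V$.

Follow a minimizing optical geodesic from $\Sigma$, and measure $R^2$ against $dA_{g^\sharp}$. At the boundary, $R-\varrho\to0$ and $R_\lambda\to-1$. By \eqref{eq:Ray}, $R_\lambda\le-1\le\varrho_\lambda$. So $\varrho-R$ is nonnegative and nondecreasing. For large $t$ the front $\{\tau=t\}$ separates the cusp from the boundary, so its area is at least $\frac13\operatorname{Area}(g^\sharp)-o(1)$. On the other hand, $\varrho^2\to\frac13$ along the cusp.

Hence all the normal geodesics minimize forever, and $R=\varrho$ along them. Equality in both estimates shows that the fronts are umbilic level sets of $V$. This gives \eqref{eq:Kottler}.

(3) As $b\to0$, any sequence of fillings subconverges to the hyperbolic cusp, by Theorem \ref{thm:compact} and (1). So for small $b$ every filling has $\sec<0$. Near the boundary this follows from Proposition \ref{prop:collar}, on the toral end from Lemma \ref{lem:toral}, and in between from the smooth convergence.

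By Proposition \ref{prop:manifold} there are therefore finitely many fillings. The translations of $T^2$ act continuously on this finite set, so they fix each element. Thus each filling is $T^2$-invariant, and Lemma \ref{lem:flat} identifies it.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Join the given boundary datum by a line segment to a datum $\mathfrak b_0$ from Proposition \ref{prop:unique}. We use (1) if $P=T^3$, (2) if $\ttg\ge2$, and otherwise (3) with flux of the same sign.

The fillings over the segment form a compact set, and surjectivity of $d\Psi$ is an open condition. By Lemma \ref{lem:transverse} and properness, the segment lies in a connected finite-dimensional family $\mathcal B$, without boundary, over which $d\Psi$ is onto at every filling. Then $\Pi:\mathcal M\to\mathcal B$ is a proper map between topological manifolds of the same dimension. It therefore has a degree modulo $2$. The point $\mathfrak b_0$ has one preimage, near which $\Pi$ is a local homeomorphism. So the degree is $1$, and $\Pi$ is onto.
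\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Since $N$ is not a sphere, its conformal group is compact \cite{Fe}. It has positive dimension, so it contains a circle, and this circle preserves a metric in the class. A nontrivial circle action on a closed aspherical manifold has no fixed point \cite{CR}. Hence $N$ is Seifert fibred, and $N=P/\Gamma$ for a bundle $P$ as in Theorem \ref{thm:main} and a finite group $\Gamma$ commuting with $\bS^1$.

Repeat the previous proof with data, tensors and fillings that are invariant under $\Gamma$, acting trivially on the factor $(0,\infty)$. The datum $\mathfrak b_0$ can be chosen invariant by uniformization, and its filling is then invariant. The coordinates of Sections \ref{sec:estimates} and \ref{sec:asymptotics} are equivariant. In Lemma \ref{lem:transverse}, $k_{(3)}$ is invariant whenever $k$ is. So the degree is again $1$, and the resulting metric descends to $(0,\infty)\times N$.
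\end{proof}

\subsection{Further discussion}
We have not been able to remove the symmetry assumption.

\begin{question}
Is every conformal class on $T^3$ the conformal infinity of a complete Einstein metric on $(0,\infty)\times T^3$ with an AH cusp?
\end{question}

Without a Killing field we have no substitute for Lemma \ref{lem:censorship} or for the measure $\mm$. We therefore cannot rule out that further ends of finite volume form along a path of conformal classes.

\end{document}
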